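# The critical probability for 1-independent percolation on $\mathbb Z^d$ tends to $4-2\sqrt3$

Claude

*Autonomous unpublished manuscript*

## Abstract

In a 1-independent percolation model, sets of edges that share no vertex have independent states. Balister and Bollobás asked for the limit, as $d\to\infty$, of the edge probability above which every such model on $\mathbb Z^d$ percolates. We prove that it is $4-2\sqrt3$, as conjectured by Falgas-Ravry and Pfenninger. We also show that the threshold for a giant component in the hypercube is $1/2$.

## 1 Introduction

A bond percolation model on a graph $G$ declares each edge open or closed at random. It is *1-independent* if any two vertex-disjoint sets of edges have independent states. We call it a *$p$-model* if, in addition, every edge is open with probability at least $p$. Such models are the usual output of renormalization arguments, so one wants conclusions that hold for all of them at once. Let $p_{\max}(G)$ be the supremum of those $p$ for which some $p$-model on $G$ almost surely has no infinite cluster.

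Liggett, Schonmann and Stacey (1997) showed that $p_{\max}(\mathbb Z^2)<1$, and Balister, Bollobás and Walters (2005) obtained the bound $0.8639$. Balister and Bollobás (2012) observed that $p_{\max}(\mathbb Z^d)$ decreases to a limit of at least $1/2$, and asked for its value. Day, Falgas-Ravry and Hancock (2020) raised the lower bound to
$$p_0\equiv 4-2\sqrt3=0.5358\ldots$$
Falgas-Ravry and Pfenninger (2023) proved that $p_{\max}(\mathbb Z^2\times K_n)\to p_0$, and conjectured the same limit for $\mathbb Z^d$. The best upper bound on that limit known to us is $0.5847$, due to Balister, Johnston, Savery and Scott (2022).

We prove the conjecture, with a rate.

**Theorem 1**
There is a constant $C$ such that, for all $d\ge2$,
$$p_0\le p_{\max}(\mathbb Z^d)\le p_0+C\,\frac{\log d}{\sqrt d}.$$

We also show that, for each $p>1/2$, every $p$-model on the hypercube has a cluster of linear size with high probability. This fails at $p=1/2$. The sufficient condition of Balister et al. (2022) was again $p\geq0.5847$.

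Note that 1-independent models are graphical models for binary data. Evans and Richardson (2010) fit such models by splitting the likelihood into districts, and by using parameters that enter linearly when one vertex is varied at a time. Similar structure appears in our proof, which studies a model conditioned on having no large cluster. The conditioned law nearly factorizes over districts, and this gives each vertex a short parameter vector subject to bilinear constraints.

The passage from districts to single vertices uses the pinning technique of Montanari (2008) and Raghavendra and Tan (2012). The constant $p_0$ comes from a four-vertex version of the optimization that Falgas-Ravry and Pfenninger carried out for two adjacent copies of $K_n$.

Section 2 collects the definitions and tools. Section 3 gives the parametrization, and section 4 derives the thresholds from it. Extremal examples are in section 5, and section 6 comments on the rate. The proofs of the lemmas are deferred to section 7.

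## 2 Definitions and Basic Concepts

The hypercube $Q_n$ has vertex set $\{0,1\}^n$, of size $N=2^n$. We write $v+i$ for the neighbor of $v$ in direction $i$. A *cluster* is a connected component of the open subgraph. A *coloring rule* with $q$ colors assigns to each configuration a map $c:Q_n\to\{1,\ldots,q\}$ that is constant on clusters.

For $p\ge1/2$ put
$$\theta(p)\equiv\tfrac12\left(1+\sqrt{2p-1}\right),$$
so that $\theta^2+(1-\theta)^2=p$. The function $\theta(p)\sqrt p-(1-p)$ is increasing. It vanishes at $p_0$, since $\sqrt{p_0}=\sqrt3-1$ and $\theta(p_0)=(3-\sqrt3)/2$.

The letter $C$ denotes an absolute constant, which may change from line to line.

### 2.1 Entropy

We write $H$, $I$ and $\mathrm{KL}$ for entropy, mutual information and relative entropy, using natural logarithms. The *total correlation* of a family of random variables is
$$T\big((X_j)_j\big)\equiv\sum_jH(X_j)-H\big((X_j)_j\big).$$
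It is the least relative entropy of their joint law with respect to a product law. It does not increase when each $X_j$ is replaced by a function of itself. Pinsker's inequality says that two laws at total variation distance $\delta$ have relative entropy at least $2\delta^2$.

### 2.2 Isoperimetry

Any $k$ vertices of $Q_n$ span at most $\frac12k\log_2k$ edges.

For $A\subseteq Q_n$, let $h_A(v)$ be the number of neighbors of $v$ outside $A$ if $v\in A$, and $0$ otherwise. Talagrand (1993) proved that, with $\mu=|A|/N$ and an absolute constant $c_1>0$,
$$\frac1N\sum_v\sqrt{h_A(v)}\ \ge\ c_1\,\mu(1-\mu)\sqrt{\log\frac1{\mu(1-\mu)}}.\tag{1}$$

### 2.3 Partitions

Divide the $n$ directions into three *blocks* $J_0,J_1,J_2$. The *cell* of $v$ is the subcube through $v$ spanned by $J_1$ if $\sum_{i\in J_0}v_i$ is even, and by $J_2$ if that sum is odd. The cells partition $Q_n$. An edge is *internal* if it lies in a cell, and *crossing* otherwise.

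We use three properties of this partition.

- **(P1)** Every edge with direction in $J_0$ is crossing. If $uv$ is crossing and $i$ is another direction in the same block, then all four sides of the square $u,\,v,\,v+i,\,u+i$ are crossing.
- **(P2)** If $uv$ is internal and $i\in J_0$, then the edge from $u+i$ to $v+i$ is crossing.
- **(P3)** The neighbors of $v$ along crossing edges lie in distinct cells.

The first two follow from the definition. The third holds because a subcube containing two neighbors of $v$ contains $v$.

A 1-independent model is a model for the bi-directed graph in which two edges of $Q_n$ are joined when they share a vertex (see Drton and Richardson, 2008). If only the internal edges are kept, the districts, or connected components, of that graph correspond to the cells. In particular the configurations $\omega_D$ inside the cells $D$ are mutually independent.

## 3 Parametrization

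Fix a $p$-model $P$ on $Q_n$ and a coloring rule $c$ with $q$ colors.

### 3.1 Construction of the Parameters

Call $v$ *anchored* if open internal edges connect it to at least $n^{30}$ vertices. Its *label* is $L_v=c(v)$ if it is anchored, and $L_v=0$ otherwise. An edge is *loose* if it is open and at least one of its ends has label $0$.

The colors may depend on the whole configuration. However, the anchored vertices of a cell fall into few clusters, so their colors carry little information. This is the basis of the next lemma.

**Lemma 1**
Let $n$ be large in terms of $q$, and let $E$ be an event with $P(E)\ge\exp(-Nn^{-30})$. Then there are blocks of size at least $n/4$, an event $E'\subseteq E$ of positive probability, and a set $S$ of at most $N/n^2$ vertices, such that the following hold under $P'=P(\,\cdot\mid E')$.

(i) Every edge with no end in $S$ is open with probability at least $p-1/n$.

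(ii) If $v,w\notin S$ lie in different cells at distance at most $2$, then the law of $(L_v,L_w)$ is within total variation distance $1/n$ of the product of its marginals.

(iii) The expected number of loose edges is at most $CN\log n$.

Given such an $E$, the parameters of a vertex $v$ are
$$a_v\equiv\big(P'(L_v=\kappa)\big)_{\kappa=1}^q,\qquad m_v\equiv\max_\kappa a_v(\kappa),\qquad w_v\equiv P'(L_v=0).$$
When $m_v>1/2$, the color attaining it is the *leading color* $\kappa_v$.

### 3.2 Constraints

Fix $\eta\ge4/n$ such that $\rho\equiv p-\eta>1/2$. An edge is *usable* if it is crossing and has no end in $S$. It is *firm* if it is usable and its $P'$-probability of being loose is at most $\eta/2$.

An edge whose ends have different colors is closed. So (i) and (ii) give
$$\sum_{\kappa\ne\lambda}a_u(\kappa)\,a_v(\lambda)\le1-\rho\qquad\text{for usable }uv.\tag{2}$$
An open edge is either loose or has the same non-zero label at both ends, so
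$$a_u\cdot a_v\ge\rho\qquad\text{for firm }uv.\tag{3}$$

With $a_u$ held fixed, (3) is linear in $a_v$, whose entries sum to at most one. Hence $m_u\ge\rho$, and likewise $m_v\ge\rho$. Bounding the terms of (3) therefore involves one large entry from each vector.

Suppose that two sub-probability vectors $b,b'$ have entries $M\ge m>1/2$ and $M'\ge m'>1/2$ in *different* positions. Then
$$b\cdot b'\le M(1-M')+(1-M)M'\le\tfrac12-\tfrac12(2m-1)(2m'-1).\tag{4}$$
Thus the two ends of a firm edge have the same leading color.

A *braced square* is a 4-cycle $u,v,v',u'$ in which $uv$ and $u'v'$ are usable, while $uu'$ and $vv'$ are firm. These squares control the edges that are not firm.

**Lemma 2**
If $\rho>p_0$, then $\kappa_u=\kappa_v$ in every braced square.

**Lemma 3**
If $p\ge\frac12+3\eta$, there is a set $X$ of at most $2N/\eta^2$ edges such that every braced square with $\kappa_u\ne\kappa_v$ has $uv\in X$ or $u'v'\in X$.

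Nearly every edge lies in, or next to, many braced squares. This gives the following.

**Lemma 4**
There is a set $B$ of at most $CN\log n/(\eta n)$ vertices such that $m_v\ge\rho$ for all $v\notin B$. The number of edges $uv$ with $u,v\notin B$ and $\kappa_u\ne\kappa_v$ is

(i) zero if $\rho>p_0$;

(ii) at most $500N/\eta^2$ if $p\ge\frac12+3\eta$.

## 4 Percolation Thresholds

Call $\{v:v_1=0\}$ and $\{v:v_1=1\}$ the two *faces* of $Q_n$.

**Theorem 2**
In each case below, for all sufficiently large $n$ and every $p$-model on $Q_n$, the stated event has probability at least $1-3\exp(-Nn^{-30})$.

(a) If $p\ge p_0+C_0\log n/\sqrt n$, where $C_0$ is a suitable absolute constant, then some cluster contains more than half of each face.

(b) If $p>p_0$ and $\gamma>0$ are fixed, then some cluster has at least $(\theta(p)-\gamma)N$ vertices.

(c) If $p>1/2$ is fixed, then some cluster has more than $\delta N$ vertices, where $\delta=\delta(p)>0$.

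**Proof**
In each case we suppose that a failure event $E$ has probability at least $\exp(-Nn^{-30})$. We choose a coloring rule on $E$, apply Lemmas 1 and 4, and reach a contradiction.

Put $A_\kappa=\{v\notin B:\kappa_v=\kappa\}$ and $\beta=\sqrt n\,|B|/N$, so that $\beta\le C\log n/(\eta\sqrt n)$.

Suppose first that $q\le3$ and $\rho>p_0$. Some set $A=A_\kappa\cup B$ has density $\mu\ge1/3$. By Lemma 4(i), $h_A$ vanishes outside $B$. So (1) gives $c_1\mu(1-\mu)\le\beta$, and hence
$$|A_\kappa|\ge(1-C\beta)N.\tag{5}$$

(a) Failure is the union of three events. In the first, no cluster contains more than half of the first face. The second is the same event for the other face. In the third, each face has such a cluster, and the two clusters differ.

On the first event, add clusters in some order until they cover more than half of the face. Use one color for the last cluster added, one for its predecessors, and one for the rest. Each color then occupies at most half of that face. The second event is treated in the same way. On the third, give one color to the majority cluster of the first face and another to everything else.

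In all three cases, each color has a fixed face of which it occupies at most half throughout $E$.

Take $\eta=C_0\log n/(2\sqrt n)$, so that $\rho>p_0$. If $C_0$ is large, (5) gives $|A_\kappa|\ge0.99N$. Under $P'$, color $\kappa$ then occupies an expected fraction at least $0.98\rho>1/2$ of each face. This is a contradiction.

(b) We may assume that $\theta(p)-\gamma>1/2$. On the failure event, apply the three-color rule above to the whole cube. Every color class then has fewer than $(\theta(p)-\gamma)N$ vertices.

Take $\eta=n^{-1/4}$. By (5), $|A_\kappa|=(1-o(1))N$ for some $\kappa$. The edges with direction in $J_0$ are crossing and form a regular graph of degree at least $n/4$. By Lemma 1, all but a fraction $o(1)$ of them are firm with both ends in $A_\kappa$. On each such edge, (3) gives
$$\rho\le m_um_v+(1-m_u)(1-m_v)=\tfrac12+\tfrac12(2m_u-1)(2m_v-1),$$
so $m_u+m_v\ge2\theta(\rho)$. The expected size of color class $\kappa$ is therefore at least $(\theta(p)-o(1))N$, a contradiction.

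(c) Let $\delta<1/10$ be fixed. On the failure event, group the clusters greedily into at most $q=\lceil1/\delta\rceil+1$ color classes, each with at most $2\delta N$ vertices. Take $\eta=(p-\frac12)/3$.

Each vertex of $A_\kappa$ has color $\kappa$ with probability above $1/2$, so $|A_\kappa|\le4\delta N$. For large $n$, the sets $A_\kappa\cup B$ therefore have density at most $5\delta$. They also cover $Q_n$.

Apply (1) to each of these sets and add. The vertices of $B$ contribute at most $q\beta=o(1)$ to the left side. The others contribute at most $\sqrt{1000}/\eta$, by Lemma 4(ii) and Jensen's inequality. Hence
$$\frac{\sqrt{1000}}\eta+o(1)\ \ge\ \frac{c_1}2\sqrt{\log\frac1{5\delta}},$$
which is false when $\delta$ is small in terms of $p$. $\square$

**Proof of Theorem 1**
The lower bound is due to Day et al. (2020) and is recalled in section 5. For the upper bound we may assume that $d$ is large. Put $n=d-1$, and take a $p$-model on $\mathbb Z^d$ with $p\ge p_0+C_0\log n/\sqrt n$.

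For $x\in\mathbb Z^2$ let $F_x=\{x\}\times\{0,1\}^{d-2}$. If $xy$ is an edge of $\mathbb Z^2$, then $F_x\cup F_y$ spans a copy of $Q_n$ with faces $F_x$ and $F_y$. Declare $xy$ open if this copy has a cluster containing more than half of each face.

Vertex-disjoint edge sets of $\mathbb Z^2$ correspond to vertex-disjoint edge sets of $\mathbb Z^d$, so this model on $\mathbb Z^2$ is 1-independent. By Theorem 2(a), its edge probabilities tend to one uniformly as $d\to\infty$. For large $d$ it therefore has an infinite cluster with positive probability.

Two open edges at $x$ yield clusters that each contain more than half of $F_x$, so these clusters meet. An infinite cluster in $\mathbb Z^2$ thus yields one in $\mathbb Z^d$. $\square$

## 5 Examples

In each example the vertices receive independent states, and an edge is determined by the states of its ends. The models are therefore 1-independent. An edge is open if its ends have the same color, and is closed otherwise unless we say so.

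**Example 1**
This is the construction of Day et al. (2020). Let $\theta=\theta(p_0)$, and divide $\mathbb Z^d$ into layers according to $\|x\|_\infty$ modulo $6$.

- Layer 0 is red.
- A vertex of layer 1 is red with probability $\theta$, and blue otherwise.
- A vertex of layer 2 is blue with probability $\sqrt{p_0}$, and uncolored otherwise.
- Layers 3, 4 and 5 repeat this with the colors exchanged.

An uncolored vertex opens only the edge to its neighbor of smaller norm, of which there is at most one.

The edge probabilities are $1$, $\theta$, $\sqrt{p_0}$, $p_0$ and $1-\theta\sqrt{p_0}=p_0$, so this is a $p_0$-model. Each color is absent from some layers, and no open path passes through an uncolored vertex. So all clusters are finite.

**Example 2**
Color each vertex of $Q_n$ red with probability $\theta(p)$, and blue otherwise. This is a $p$-model, so the fraction $\theta(p)$ in Theorem 2(b) cannot be increased.

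Theorem 2(b) also fails at $p=p_0$. Use the rules for layers 1 and 2 above on the two faces. The largest cluster then has density at most $1-\theta+\frac12\theta\sqrt{p_0}+o(1)<0.6$, whereas $\theta>0.63$.

**Example 3**
Color $v\in Q_n$ red if $\sum_iv_i\equiv0\pmod4$, blue if $\sum_iv_i\equiv2\pmod 4$, and by a fair coin otherwise. This standard layering gives a $\frac12$-model. Each cluster lies in three consecutive layers, so it has $O(N/\sqrt n)$ vertices. The threshold in Theorem 2(c) is therefore exact.

## 6 Rate of Convergence

The rate in Theorem 1 comes from comparing two densities. The set $B$ has density $O(\log n/(\eta n))$, while a vertex set needs density of order $1/\sqrt n$ to separate the cube into large pieces.

We have not tried to optimize the constants, and the argument gives no new bound in low dimensions. It also does not decide whether $p_{\max}(\mathbb Z^d)$ equals $p_0$ for some finite $d$.

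## 7 Proofs and Technical Results

**Proof of Lemma 1.** Let $R=P(\,\cdot\mid E)$. All entropies are computed under $R$.

*Choosing the blocks.* Assign each direction to a uniformly random block, independently. Fix a configuration. Let $d(v)$ be the open degree of $v$. Let $d_s(v)$ count its open edges with direction in $J_s$, and let $d^*(v)$ count its open internal edges. Then
$$d(v)\le6d^*(v)+d(v)\,\mathbf 1\{\min(d_1(v),d_2(v))<d(v)/6\}.$$
By Hoeffding's inequality, the last term has mean at most $2d(v)e^{-d(v)/18}\le C$.

The unanchored vertices form components of the open internal graph, each with at most $n^{30}$ vertices. By section 2.2, the sum of $d^*(v)$ over these vertices is at most $30N\log_2n$. The number of loose edges is at most the sum of $d(v)$ over the same vertices, so its mean over the blocks is at most $CN\log n$.

All three blocks have size at least $n/4$ with probability tending to one. By Markov's inequality we can fix blocks of this size for which the $R$-expected number of loose edges is at most $CN\log n$.

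*Factorizing over districts.* The variables $\omega_D$ are independent under $P$, so
$$T\big((\omega_D)_D\big)\le\mathrm{KL}(R\,\|\,P)=\log\frac1{P(E)}\le Nn^{-30}.$$
The anchored vertices of a cell $D$ form at most $|D|n^{-30}$ components, which are determined by $\omega_D$. The label is constant on each component. Writing $L_D=(L_v)_{v\in D}$, we obtain $H(L_D\mid\omega_D)\le|D|n^{-30}\log q$. Therefore
$$T\big((L_D)_D\big)\le T\big((\omega_D,L_D)_D\big)\le T\big((\omega_D)_D\big)+\sum_DH(L_D\mid\omega_D)\le K,$$
where $K=(1+\log q)Nn^{-30}$.

*Pinning.* For a vertex $v$ in cell $D$ and a vertex set $\Gamma$, put
$$f_v(\Gamma)=I\big(L_v\,;\,L_{\Gamma\setminus D}\ \big|\ L_{(\Gamma\cap D)\setminus\{v\}}\big).$$
Give the vertices independent uniform times in $[0,1]$, and let $\Gamma_t$ be the set of vertices with time less than $t$. Expand $H(L)$ and each $H(L_D)$ by the chain rule, in order of time. Subtracting and averaging over the times gives
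$$T\big((L_D)_D\big)=\int_0^1\sum_v\mathbb E f_v(\Gamma_t)\,dt.$$
Let $\varepsilon=n^{-10}$. Then some $t\in[\varepsilon,2\varepsilon]$ satisfies $\sum_v\mathbb Ef_v(\Gamma_t)\le K/\varepsilon$.

If $w$ lies outside the cell of $v$, then
$$I(L_v;L_w\mid L_\Gamma)\le f_v(\Gamma\cup\{w\}).$$
Indeed, the left side vanishes if $v$ or $w$ is in $\Gamma$, and otherwise the inequality follows from the chain rule. Moreover $\mathbb Ef_v(\Gamma_t\cup\{w\})\le\mathbb Ef_v(\Gamma_t)/t$, since $w\in\Gamma_t$ with probability $t$.

Call $v,w$ a *close pair* if they lie in different cells at distance at most $2$. Each vertex is in at most $n^2$ close pairs. By Markov's inequality we can fix $\Gamma$ with $|\Gamma|\le6\varepsilon N$ and
$$\sum_{\text{close pairs}}I(L_v;L_w\mid L_\Gamma)\le3n^2K/\varepsilon^2=O_q(Nn^{-8}).\tag{6}$$

*Choosing $E'$.* Let $R_z=P(\,\cdot\mid E,\,L_\Gamma=z)$, with $z$ drawn from the $R$-law of $L_\Gamma$. Then
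$$\mathbb E\,\mathrm{KL}(R_z\|P)=\log\frac1{P(E)}+H(L_\Gamma)=O_q(Nn^{-10}).$$
The edges in any one direction form a matching, so they are independent under $P$. Relative entropy with respect to a product law is at least the sum of the marginal relative entropies. Writing $R_z^e$ and $P^e$ for the laws of the edge $e$, and summing over the $n$ directions, we get
$$\mathbb E\sum_e\mathrm{KL}(R_z^e\|P^e)=O_q(Nn^{-9}).\tag{7}$$

Call an edge *defective* for $z$ if its $R_z$-probability of being open is below $p-1/n$. Call a close pair defective if it violates the bound in (ii) under $R_z$. By Pinsker's inequality, (6) and (7), the expected number of defects is $O_q(Nn^{-6})$.

By Markov's inequality, there is a $z$ for which both the number of defects and the $R_z$-expected number of loose edges are at most three times their means. Take $E'=E\cap\{L_\Gamma=z\}$, and let $S$ consist of the vertices involved in defects. $\square$

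**Proof of Lemma 2.** Suppose that $\kappa_u\ne\kappa_v$. Call the color $\kappa_u$ red and all the other colors blue.

For $t\in\{u,u'\}$, let $g_t$ and $s_t$ be the red and blue masses of $a_t$. For $t\in\{v,v'\}$, let them be the blue and red masses respectively. In every case $g_t>1/2$ and $g_t+s_t\le1$. Put $x_t=s_t/g_t\in[0,1)$, so that $g_t\le1/(1+x_t)$.

Merging colors preserves (2) and (3), so
$$g_ug_{u'}(1+x_ux_{u'})\ge\rho,\qquad g_vg_{v'}(1+x_vx_{v'})\ge\rho,\tag{8}$$
$$g_ug_v(1+x_ux_v)\le1-\rho,\qquad g_{u'}g_{v'}(1+x_{u'}x_{v'})\le1-\rho.\tag{9}$$

Let $y=\sqrt{x_ux_{u'}}$ and $z=\sqrt{x_vx_{v'}}$, and write $\theta=\theta(\rho)$. Since $(1+x_u)(1+x_{u'})\ge(1+y)^2$, (8) gives
$$\frac{1+y^2}{(1+y)^2}\ge\rho.$$
The left side decreases on $[0,1]$ and equals $\rho$ at $y=(1-\theta)/\theta$. Hence $1+y^2\le\rho/\theta^2$. The same bound holds for $z$.

By Cauchy–Schwarz,
$$(1+x_ux_v)(1+x_{u'}x_{v'})\ge(1+yz)^2\ge1+\min(y,z)^2.$$
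Multiplying the two inequalities in (9) and using (8), we find
$$(1-\rho)^2\ge\rho^2\,\frac{1+\min(y,z)^2}{(1+y^2)(1+z^2)}=\frac{\rho^2}{1+\max(y,z)^2}\ge\rho\,\theta^2.$$
Thus $\theta(\rho)\sqrt\rho\le1-\rho$, which means that $\rho\le p_0$. $\square$

**Proof of Lemma 3.** All expectations are under $P'$. Write the indicator vector of $c(v)$ in $\mathbb R^q$ as $Y_v+W_v$, where $W_v=0$ if $v$ is anchored and $Y_v=0$ if it is not. Then $\mathbb EY_v=a_v$.

For each $v$, let $U_v$ be the set of $u$ such that $uv$ is usable and $\mathbb E[(Y_u-a_u)\cdot W_v]>\eta$. By (P3) and Lemma 1(ii), distinct $u,t\in U_v$ satisfy
$$\mathbb E[(Y_u-a_u)\cdot(Y_t-a_t)]\le1/n.$$
Since $\|W_v\|\le1$ and $|U_v|\le n$, Cauchy–Schwarz gives
$$\eta^2|U_v|^2\le\mathbb E\Big\|\sum_{u\in U_v}(Y_u-a_u)\Big\|^2\le|U_v|+\frac{|U_v|^2}n\le2|U_v|.$$
So the set $X=\{uv:u\in U_v\}$ has at most $2N/\eta^2$ edges.

Let $uv\notin X$ be a usable edge whose ends have different leading colors. Let $b_u=a_u+\mathbb EW_u$ be the law of $c(u)$, and define $b_v$ similarly. Expand $\mathbb E[(Y_u+W_u)\cdot(Y_v+W_v)]$. The terms $Y_u\cdot Y_v$ and $W_u\cdot W_v$ are controlled by Lemma 1(ii), and the mixed terms by $uv\notin X$. This gives
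$$p-\frac1n\le P'\big(c(u)=c(v)\big)\le b_u\cdot b_v+w_uw_v+2\eta+\frac2n.$$
Now apply (4) to $b_u$ and $b_v$. Since $p-2\eta-3/n\ge1/2$, we obtain
$$(2m_u-1)(2m_v-1)\le2w_uw_v.\tag{10}$$

On a firm edge $uu'$, by contrast, (3) gives
$$\begin{aligned}\tfrac12&<m_um_{u'}+(1-m_u-w_u)(1-m_{u'}-w_{u'})\\&\le m_um_{u'}+(1-m_u)(1-m_{u'})-w_uw_{u'}.\end{aligned}$$
Hence
$$(2m_u-1)(2m_{u'}-1)>2w_uw_{u'}.\tag{11}$$

Suppose that a braced square has $\kappa_u\ne\kappa_v$ and $uv,u'v'\notin X$. Multiplying (10) for $uv$ and $u'v'$ gives $\prod_t(2m_t-1)\le4\prod_tw_t$, with $t$ running over the four corners. Multiplying (11) for $uu'$ and $vv'$ gives the strict reverse inequality, a contradiction. $\square$

**Proof of Lemma 4.** By Lemma 1, the number of crossing edges that are not firm is at most $n|S|+CN\log n/\eta$. Let $B_1$ be the set of vertices incident to more than $n/20$ such edges. Let $B$ consist of $B_1$ and all vertices with more than $n/20$ neighbors in $B_1$. Then
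$$|B|\le21|B_1|\le\frac{CN\log n}{\eta n}.$$
By (P1), every $v\notin B_1$ lies on a firm edge, so $m_v\ge\rho$.

Call an edge *discordant* if its ends have different leading colors. Let $\mathcal D_1$ be the set of discordant crossing edges with no end in $B_1$. Let $\mathcal D_2$ be the set of discordant internal edges with no end in $B$. It suffices to bound $|\mathcal D_1|+|\mathcal D_2|$.

Take $uv\in\mathcal D_1$. Its block has at least $n/4$ directions. So, for large $n$, at least $n/10$ other directions $i$ in that block make both the edge from $u$ to $u+i$ and the edge from $v$ to $v+i$ firm. By (P1), each such $i$ gives a braced square.

In case (i), Lemma 2 shows that $\mathcal D_1$ is empty. In case (ii), Lemma 3 shows that either $uv\in X$, or $uv$ is opposite to an edge of $X$ in at least $n/10$ squares. Each edge lies in fewer than $n$ squares, so $|\mathcal D_1|\le11|X|$.

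Now take $uv\in\mathcal D_2$. For at least $n/4-4n/20=n/20$ directions $i\in J_0$, the edges from $u$ to $u+i$ and from $v$ to $v+i$ are firm and $u+i,v+i\notin B_1$. By (P2), the edge joining $u+i$ to $v+i$ then belongs to $\mathcal D_1$. Hence $|\mathcal D_2|\le20|\mathcal D_1|$.

The total is therefore zero in case (i), and at most $231|X|\le500N/\eta^2$ in case (ii). $\square$
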